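# Restricted Shortest Paths: A Strongly Polynomial Near-Linear Algorithm and a Near-Linear FPTAS

Claude

*Autonomous unpublished manuscript*

**Abstract.** The restricted shortest path problem asks for a shortest path whose cost is within a budget. We give a deterministic, strongly polynomial, single-source $(1+\varepsilon,1+\varepsilon)$-approximation for directed graphs in time $\tilde O(m/\varepsilon^2)$. This resolves an open problem of Ashvinkumar (2026). The running time depends only logarithmically on the precision required of one of the two weights. For integer costs and budget $C$, we obtain a $(1+\varepsilon)$-approximation for a given target that **does not violate the budget**, in time $\tilde O(m\varepsilon^{-2}\log(nC))$. The previous bound for this classical problem was $\tilde O(mn/\varepsilon)$. The proof combines the alive/dead recursion of McCauley et al. for offline incremental shortest paths with an interpolated dynamic program.

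## 1. Introduction

Let $G=(V,E)$ be a directed graph without loops, with $n\ge2$ vertices, $m\le n^{O(1)}$ edges, and a source $s$. Each edge has a *length* $\ell_e\ge0$ and a *cost* $c_e\ge0$. Given a budget $C>0$, let $\mathrm{OPT}(t)$ be the minimum length of an $s$–$t$ path of cost at most $C$, or $\infty$ if there is none. Computing $\mathrm{OPT}(t)$ is NP-hard.

An algorithm is *$(\alpha,\beta)$-approximate* for $t$ if it returns a value $\lambda(t)\le\alpha\,\mathrm{OPT}(t)$ and, whenever $\lambda(t)<\infty$, can produce an $s$–$t$ walk of length at most $\lambda(t)$ and cost at most $\beta C$. Deleting cycles turns the walk into a path. A *single-source* algorithm does this for every $t$.

### Previous results

Let $W$ be the ratio of the largest to the smallest positive length. The notation $\tilde O$ hides factors polylogarithmic in $n/\varepsilon$.

| Reference | Guarantee | Scope | Time |
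|---|---|---|---|
| Lorenz–Raz [LR01], improving Hassin [Has92]; see also [XZTT08, Hol17] | $(1+\varepsilon,1)$ | one target | $\tilde O(mn/\varepsilon)$ |
| Goel et al. [GRKL01] | $(1,1+\varepsilon)$ | single source | $\tilde O(mn/\varepsilon)$ |
| Bernstein [Ber12], randomized | $(1+\varepsilon,1+\varepsilon)$ | single source, undirected | $m^{1+o(1)}$ for fixed $\varepsilon$ |
| Ashvinkumar–Bernstein–Karczmarz [ABK25], randomized | $(1+\varepsilon,1+\varepsilon)$ | single source | $\tilde O(\min\{n^2,mn^{3/5}\}\log(nW))$ for fixed $\varepsilon$ |
| Ashvinkumar [Ash26] | $(1+\varepsilon,1+\varepsilon)$ | single source | $\tilde O(m\varepsilon^{-9}\log(nW))$ |

These results leave two problems.

1. **Can the dependence on $W$ be removed?** For the single-source problem, [Ash26] states that "it remains open to give a strongly polynomial near-linear time algorithm (in fact, sub-$mn$ time)".
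2. **Can the $mn$ bound be beaten with one-sided error?** All the faster algorithms above relax both the objective and the constraint. To our knowledge, $\tilde O(mn/\varepsilon)$ remains the best bound for either one-sided guarantee, even for polynomially bounded integer weights.

### New results

We answer both questions affirmatively. Write $D=m+n\log n$ for the running time of Dijkstra's algorithm [FT87]. Let $\varepsilon,\eta\in(0,1]$. All our algorithms are deterministic.

**Theorem 1.** For arbitrary nonnegative lengths and costs, there is a single-source $(1+\eta,1+\varepsilon)$-approximate algorithm with running time
$$O\big(D\,(\varepsilon^{-2}\log(n/\eta)+\varepsilon^{-1}\log^2 n)\big).$$
Afterwards, the walk for any target can be reported in time $O(\varepsilon^{-2}\log(n/\eta))$ plus $O(1)$ per edge. In particular, $\eta=\varepsilon$ gives a strongly polynomial $\tilde O(m/\varepsilon^2)$ algorithm.

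**Theorem 2.**

- **(a)** If the lengths are integers in $[0,U]$, with $U\ge1$, there is a single-source $(1,1+\varepsilon)$-approximate algorithm with running time $O(D\varepsilon^{-2}\log(nU))$.
- **(b)** If the costs and $C$ are integers, there is a $(1+\varepsilon,1)$-approximate algorithm for one target with running time $O(D(\varepsilon^{-2}+\log n)\log(nC))$. For all targets, the time is $O(D\varepsilon^{-2}\log(nC)\log(nW))$.

For example, take unit costs in (a). In near-linear time we then find a path with at most $(1+\varepsilon)h$ edges that is no longer than the best path with at most $h$ edges. Without this slack, the $O(mh)$ Bellman–Ford bound is conditionally optimal [KP23].

Section 6 shows that the dependence on $W$ in the all-targets part of (b) cannot be removed unless APSP has a truly subcubic algorithm.

**Model.** We count arithmetic operations and comparisons. In Theorem 1, the input weights are used only for sorting, one Dijkstra computation, rounding to short integers by binary search, and rescaling the output. All other arithmetic, including integer division, is on numbers of $O(\log(n/(\varepsilon\eta)))$ bits. The tables in Theorem 2 use $O(\log(nU/\varepsilon))$ and $O(\log(nC/\varepsilon))$ bits, respectively.

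### Ideas and credit

McCauley, Moseley, Niaparast, Niaparast and Singh [MMNNS25] compute approximate distances in all graphs of a known insertion sequence in near-linear total time. A related offline algorithm appears in [GK25]. The key idea is to call a vertex *dead* in a time interval if its rounded distance is the same at both ends. Dead vertices act as sources with known values. Only *alive* vertices are processed, and monotonicity bounds how often a vertex is alive.

Our problem is static, but we treat the **length scale as time**. We insert edges in order of length and track distances with respect to cost. We then apply the alive/dead principle to the states (vertex, remaining budget) of a dynamic program. At a given scale, a state is dead if it is out of reach, or if it is already reachable using edges of negligible length. Each state is alive at only two scales, so all scales together cost as much as one.

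The dynamic program builds on that of [Ash26], which measures both weights with Poisson clocks, minimizes a failure probability by one Dijkstra computation per layer, and derandomizes with an exponential potential. Randomized discretization [CSS08] and interpolation in the budget [KV10] also have earlier uses. We discretize only one weight coarsely. The other is the *value* of the table, and running out of budget incurs a large finite penalty $M$. Only $O(\varepsilon^{-2}\log M)$ layers are needed, and a deterministic rule (Lemma 5) extracts a walk with no loss in value. This is what makes one-sided error possible.

## 2. An interpolated table

Fix integers $q\ge16$ and $M\ge2$, and set
$$\theta=1/q,\qquad K=q^2\lceil\log_2M\rceil,\qquad J=(1+4\theta)K,\qquad B=2K. \tag{1}$$
Then $\theta K\ge16$ and $J<B$ are integers, and $\theta^2K\ge\ln M$.

In this section each edge has an integer *weight* $w_e\ge0$ and a *load* $\kappa_e\ge0$ that is a multiple of $1/n$. Write $\kappa_e=k_e+p_e$, with $k_e$ an integer and $p_e\in[0,1)$. Each vertex has thresholds $0\le a(v)\le b(v)\le B$, with $a(s)=b(s)=0$.

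A *state* is a pair $(v,j)$, where $j<B$ is an integer, possibly negative. Think of $j$ as the load available for reaching $v$. The state is

- *failed* if $j<a(v)$, in which case we set $f(v,j)=M$;
- *finished* if $j\ge b(v)$, in which case we set $f(v,j)=0$;
- *alive* otherwise.

Values are computed only for alive states. For an edge $e=(u,v)$, define
$$R_e(j)=w_e+\big\lceil(1-p_e)f(u,j-k_e)+p_e f(u,j-k_e-1)\big\rceil .$$

**Lemma 3 (construction).** One can assign integers $f(v,j)\in[0,M]$ to the alive states, and order those states, so that:

- **(T1)** $f(v,j)\le f(v,j-1)$ for every state.
- **(T2)** $f(v,j)\le R_e(j)$ for every alive state $(v,j)$ and every edge $e$ into $v$.
- **(T3)** Every alive state $(v,j)$ has a pointer. It is either *wait*, with $f(v,j)=f(v,j-1)$, or an edge $e$ into $v$, with $f(v,j)=R_e(j)$. Every alive state used on the right side of this equation precedes $(v,j)$.

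Given the lists $A_j=\{v:(v,j)\text{ is alive}\}$ and a constant-time test for the type of a state, this takes time
$$O\Big(B+\sum_{(v,j)\text{ alive}}(\deg^-(v)+\log n)\Big).$$

*Proof.* Process $j=0,\dots,B-1$ in order. Scan the edges entering $A_j$. Call such an edge $e=(u,v)$ *internal* if $k_e=0$ and $u\in A_j$. For every other such edge, $R_e(j)$ is already known.

Give each $v\in A_j$ the key equal to the minimum of $f(v,j-1)$ and the values $R_e(j)$ of its non-internal incoming edges. Repeatedly extract a vertex $u$ of minimum key and set $f(u,j)$ to that key. For each internal edge $e=(u,v)$ with $v$ not yet extracted, lower the key of $v$ to $R_e(j)$ if that is smaller. The pointer records which option gave the final key.

The initial keys ensure $f\le M$ and (T1) for alive states. For the other states (T1) is immediate. Ordering by layer and then by extraction time gives (T3).

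For an internal edge $e=(u,v)$, (T1) gives $R_e(j)\ge f(u,j)$. Hence the extracted keys in a layer are nondecreasing. If $u$ is extracted before $v$, the key update ensures (T2). Otherwise $f(v,j)\le f(u,j)\le R_e(j)$. Non-internal edges satisfy (T2) by initialization. A Fibonacci heap gives the time bound. ∎

The next lemma shows that the table is nearly as good as any fixed path, given slightly more load.

**Lemma 4 (upper bound).** Let $0\le y\le K$, and let $P$ be a simple $s$–$t$ path with $\kappa(P)\le y+1$. Suppose that every prefix $P'$ of $P$, ending at $v$ say, satisfies $a(v)\le\kappa(P')+\theta K$. Then for every integer $j$ with $y+4\theta K-1\le j<B$,
$$f(t,j)\le w(P)+n.$$

*Proof.* Let $P_i$ be the prefix with $i$ edges, ending at $v_i$. Put
$$\varphi_i(j)=M\exp\Big(\theta\big[(1+\theta)\kappa(P_i)+\theta K-j\big]\Big).$$
We prove by induction on $i$ that, for all integers $j<B$,
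$$f(v_i,j)\le w(P_i)+i+\varphi_i(j). \tag{2}$$

If $(v_i,j)$ is failed, then $j<\kappa(P_i)+\theta K$, so $\varphi_i(j)\ge M$. If it is finished, then $f(v_i,j)=0$. So (2) holds in both cases, and these cases cover $i=0$.

Otherwise let $e$ be the last edge of $P_i$. By (T2) and induction,
$$f(v_i,j)\le w(P_i)+i+\varphi_{i-1}(j)\exp(\theta k_e)\big(1+p_e(\exp(\theta)-1)\big).$$
Since $\exp(\theta)-1\le\theta(1+\theta)$, the factor multiplying $\varphi_{i-1}(j)$ is at most $\exp(\theta(1+\theta)\kappa_e)$. This proves (2).

For the whole path and $j$ as in the statement,
$$(1+\theta)\kappa(P)+\theta K-j\le-2\theta K+2+\theta\le-\theta K.$$
The last term of (2) is therefore at most $M\exp(-\theta^2K)\le1$. Finally, $P$ has at most $n-1$ edges. ∎

Conversely, every entry below $M$ yields an actual walk, with no loss in weight.

**Lemma 5 (extraction).** Suppose $j_0\le J$ and $f(t,j_0)<M$. Then we can find a finished state $(z,j_1)$ with $j_1\le j_0$, and a $z$–$t$ walk $Q$, such that
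$$w(Q)\le f(t,j_0)\qquad\text{and}\qquad j_1+\kappa(Q)\le j_0+4\theta K.$$
The walk has at most $nB$ edges and is found in time $O(B+|Q|)$.

*Proof.* Let $F=f(t,j_0)+1\le M$. We maintain a state $(v,j)$, a $v$–$t$ walk $Q$, and the *slack*
$$\sigma=F-w(Q)-f(v,j).$$
Initially the state is $(t,j_0)$, the walk is empty, and $\sigma=1$.

While the state is alive, follow its pointer. For *wait*, decrease $j$ by one, which leaves $\sigma$ unchanged. For an edge $e=(u,v)$, let
$$\Delta=f(u,j-k_e-1)-f(u,j-k_e),\qquad 
\nu=\begin{cases}k_e+1&\text{if }\Delta\le\theta\sigma,\\ k_e&\text{otherwise.}\end{cases}$$
Prepend $e$ to $Q$ and move to $(u,j-\nu)$. Thus we round the load up when doing so uses little slack, and down otherwise.

Let $r=\kappa_e-\nu\in[-1,1)$ be the rounding error of this step. We have
$$f(v,j)\ge w_e+f(u,j-k_e)+p_e\Delta,\qquad f(u,j-\nu)=f(u,j-k_e)+(\nu-k_e)\Delta.$$
Hence the new slack satisfies
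$$\sigma'\ge\sigma+r\Delta\ge(1+\theta r)\sigma. \tag{3}$$
The second inequality holds because either $r<0$ and $\Delta\le\theta\sigma$, or $r\ge0$ and $\Delta>\theta\sigma$. In particular, the slack stays positive.

By (T3), no alive state is visited twice. So after at most $nB$ steps, of which at most $B$ are waits, we stop at a state $(z,j_1)$ that is not alive. Positive slack gives $f(z,j_1)<F\le M$, so this state is finished and $j_1\ge0$. It also gives $w(Q)<F$, so $w(Q)\le f(t,j_0)$ by integrality.

It remains to bound the load. The slack starts at $1$ and ends at most $M$. Use (3) and the inequality $\ln(1+x)\ge x-x^2$ for $|x|\le1/2$. Summing over the edge steps gives
$$\theta\sum r-\theta^2\sum r^2\le\ln M\le\theta^2K.$$
In each step $r^2\le|r|\le\kappa_e+\nu$. Also $\sum\nu\le j_0-j_1$. Therefore
$$(1-\theta)\kappa(Q)\le(1+\theta)(j_0-j_1)+\theta K.$$
Since $j_1\ge0$, $j_0\le(1+4\theta)K$ and $\theta\le1/12$, we conclude that
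$$j_1+\kappa(Q)\le j_0+\frac{2\theta j_0+\theta K}{1-\theta}\le j_0+\frac{3+8\theta}{1-\theta}\,\theta K\le j_0+4\theta K. \qquad ∎$$

## 3. The offline incremental recursion

The following lemma is the recursion of [MMNNS25]. We need additive error, monotone estimates and witness walks, so we prove it in that form.

Let $T=2^H$ with $H\ge1$. Let $G_0\subseteq\dots\subseteq G_T=G$ be graphs on $V$, with $G_0$ edgeless, specified by an insertion time for each edge. Let $\operatorname{dist}_i(v)$ be the minimum load of an $s$–$v$ path in $G_i$. Let $g>0$ be such that $B/g$ is an integer.

**Lemma 6.** There are values $x_i(v)\in\{0,g,2g,\dots,B\}$, with $x_i(s)=0$ for all $i$, such that:

- **(O1)** $B=x_0(v)\ge x_1(v)\ge\dots\ge x_T(v)=0$ for $v\ne s$.
- **(O2)** $x_i(v)\le\operatorname{dist}_i(v)+gH$.
- **(O3)** If $i<T$ and $x_i(v)<B$, then $G_i$ contains a *witness*: an $s$–$v$ walk with load at most $x_i(v)$ and at most $nH$ edges.

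In time $O(T+DHB/g)$ we can list all *breakpoints*, meaning pairs $(v,i)$ with $x_i(v)<x_{i-1}(v)$, together with these two values. For each breakpoint with $i<T$, we also obtain a pointer from which its witness can be read in constant time per edge.

*Proof.* Define $x_0$ and $x_T$ as stated, and recurse on $[0,T]$. In a call $[\mathrm{lo},\mathrm{hi}]$, the values at both endpoints are known. A vertex is *dead* if its two values agree, and *alive* otherwise. The source is always dead.

If $\mathrm{hi}=\mathrm{lo}+1$, output the alive vertices as breakpoints. Otherwise let $i$ be the midpoint. A dead vertex keeps its value at time $i$.

For an alive vertex $v$, let $y(v)$ be the minimum of $x_i(u)+\kappa(P)$ over all paths $P$ in $G_i$ that start at a dead vertex $u$, then visit only alive vertices, and end at $v$. One Dijkstra computation on the edges entering alive vertices finds all $y(v)$. Set
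$$x_i(v)=\min\Big\{x_{\mathrm{lo}}(v),\ \max\big\{x_{\mathrm{hi}}(v),\ g\lceil y(v)/g\rceil\big\}\Big\},$$
and recurse on both halves. Since $x_{\mathrm{hi}}\le x_i\le x_{\mathrm{lo}}$, (O1) holds.

Give times $0$ and $T$ depth $0$, time $T/2$ depth $1$, and so on. Depths are at most $H$, and a midpoint is deeper than both of its endpoints. We prove (O2) and (O3) by induction, with $H$ replaced by the depth $d$ of $i$. Both are immediate at depth $0$.

*(O2).* For every vertex $u$,
$$x_{\mathrm{hi}}(u)\le\operatorname{dist}_{\mathrm{hi}}(u)+g(d-1)\le\operatorname{dist}_i(u)+g(d-1). \tag{4}$$
This settles dead vertices. For an alive vertex $v$ reachable in $G_i$, apply (4) to the last dead vertex on a minimum-load path to $v$. This gives $y(v)\le\operatorname{dist}_i(v)+g(d-1)$. Hence both terms of the maximum defining $x_i(v)$ are at most $\operatorname{dist}_i(v)+gd$.

*(O3).* If $x_i(v)=x_{\mathrm{lo}}(v)<B$, reuse the witness from time $\mathrm{lo}$. Otherwise $y(v)\le x_i(v)<B$. The path attaining $y(v)$ then starts at a dead vertex $u$ with $x_{\mathrm{lo}}(u)=x_i(u)<B$. Append this path to the witness of $u$ at time $\mathrm{lo}$. The resulting load is at most $y(v)$, and fewer than $n$ edges are added.

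*Time.* Run the recursion depth first. Each call holds a list of its alive vertices, with their endpoint values and witness pointers. When a vertex becomes dead on entering a call, write its value and its left-endpoint witness pointer to a global array. That entry stays valid until the call returns. Keep all Dijkstra forests, with each root linked to the witness it extends.

A call thus costs $O(1)$ plus $O(\deg^-(v)+\log n)$ for each alive $v$. The calls on one level have disjoint interiors, and the value of $v$ drops by at least $g$ across each call in which it is alive. So $v$ is alive in at most $B/g$ calls per level. Summing over the $H+1$ levels gives the bound. ∎

## 4. Proof of Theorem 1

Delete all edges of cost greater than $C$. Run Dijkstra's algorithm with respect to cost on the zero-length edges. This finds every target with $\mathrm{OPT}(t)=0$, and for these we set $\lambda(t)=0$. We now handle the other targets.

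**Parameters.** Let $T=2^H$ be the least power of two greater than $m+1$. Set
$$\rho=\lceil n(H+2)/\eta\rceil,\qquad M=n\rho^2,\qquad q=\lceil16/\varepsilon\rceil,$$
and define $\theta,K,J,B$ by (1). Then $B=O(\varepsilon^{-2}\log(n/\eta))$. Define the loads
$$\kappa_e=\lceil nKc_e/C\rceil/n. \tag{5}$$
Every walk $Q$ satisfies $c(Q)\le(C/K)\kappa(Q)$. Every simple path of cost at most $C$ has load at most $K+1$.

**Length scales as time.** Put the zero-length edges in class $1$. Let $L_2$ be the smallest positive length. For $i\ge2$, let class $i$ consist of the edges with length in $[L_i,\rho L_i)$, and let $L_{i+1}$ be the smallest edge length that is at least $\rho L_i$, if one exists. The last class has index $I\le m+1<T$.

Let $G_i$ contain the edges of classes at most $i$. For $2\le i\le I$, put $\mu_i=L_i/\rho$. Then:

- Every edge of $G_i$ has length less than $\rho^2\mu_i$.
- Every edge of $G_{i-2}$ has length at most $\mu_i$. For $i\le3$ such an edge has length zero. For $i\ge4$ its length is less than $L_{i-1}\le L_i/\rho$.

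Apply Lemma 6 to $G_0,\dots,G_T$ with $g=\theta K/H$. Here $B/g=2qH$ is an integer.

**One table per scale.** For $2\le i\le I$, let $f_i$ be the table of Lemma 3 on $G_i$, with loads (5) and
$$w_e=\lceil\ell_e/\mu_i\rceil\le\rho^2,\qquad a(v)=x_i(v),\qquad b(v)=x_{i-2}(v).$$
These thresholds are valid by (O1). Return
$$\lambda(t)=\min\big\{\mu_i\,(f_i(t,J)+nH)\ :\ 2\le i\le I,\ f_i(t,J)<M\big\}, \tag{6}$$
where the minimum of the empty set is $\infty$.

**Every finite estimate has a walk.** Suppose $f_i(t,J)<M$. Lemma 5 gives a finished state $(z,j_1)$ and a $z$–$t$ walk $Q$. Since the state is finished, $x_{i-2}(z)\le j_1<B$. By (O3), $G_{i-2}$ contains an $s$–$z$ walk with load at most $j_1$ and at most $nH$ edges. Its length is at most $nH\mu_i$.

The concatenation of the two walks has length at most $\mu_i(nH+f_i(t,J))$. Its load is at most $J+4\theta K=(1+8\theta)K$, so its cost is at most $(1+\varepsilon)C$.

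**The estimate is accurate.** Suppose $0<\mathrm{OPT}(t)<\infty$. Let $P$ be a simple optimal path, and let $i\ge2$ be the class of its longest edge. Then $P$ lies in $G_i$, and $L_i\le\mathrm{OPT}(t)$.

By (O2), every prefix $P'$ of $P$, ending at $v$, satisfies $x_i(v)\le\kappa(P')+\theta K$. Lemma 4 with $y=K$ and $j=J$ gives
$$f_i(t,J)\le w(P)+n\le(n-1)\rho^2+n<M.$$
Since $w(P)\le\ell(P)/\mu_i+n$,
$$\lambda(t)\le\ell(P)+n(H+2)\mu_i\le\ell(P)+\eta L_i\le(1+\eta)\mathrm{OPT}(t).$$

**Running time.** Sorting takes $O(m\log n)$ time. The loads are computed by binary search in $O(m\log(nK))$ time. An edge of class $h$ needs a binary search for $w_e$ only in tables $h$ and $h+1$, at cost $O(\log\rho)$ each. In later tables, $w_e$ is $0$ if $\ell_e=0$ and $1$ otherwise. Lemma 6 takes $O(D\varepsilon^{-1}\log^2n)$ time.

For $0\le j<B$, define
$$\tau(v,j)=\min\{i:x_i(v)\le j\}.$$
From the breakpoints we fill this array, with the corresponding witness pointers, in $O(nB)$ additional time. In table $i$, a state $(v,j)$ with $j\ge0$ is

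- failed if $i<\tau(v,j)$;
- alive if $i\in\{\tau(v,j),\ \tau(v,j)+1\}$;
- finished if $i\ge\tau(v,j)+2$.

States with $j<0$ are always failed. So the type of a state can be tested in constant time, and **each state is alive in at most two tables**.

All the lists $A_j$, for all tables, can therefore be built in $O((n+I)B)$ time. In table $i$ we scan the incoming edge lists of $G$ and skip edges outside $G_i$. By Lemma 3, all tables together take time
$$O\Big(IB+B\sum_v(\deg^-(v)+\log n)\Big)=O(DB).$$

To evaluate (6), let $\tau=\tau(t,J)$. Tables with $i<\tau$ do not contribute. Tables with $i\ge\tau+2$ have $f_i(t,J)=0$, and $\mu_i$ increases with $i$. So only $i\in\{\tau,\tau+1,\tau+2\}$ need to be inspected.

The total time is $O(DB+D\varepsilon^{-1}\log^2n)$, as claimed.

To report a walk, run Lemma 5 and prepend the witness stored with $\tau(z,j_1)$, which is empty if $z=s$. This witness has load at most $j_1$ and at most $nH$ edges. It lies in $G_{i-2}$ because $\tau(z,j_1)\le i-2$. ∎

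## 5. Proof of Theorem 2

In this section we use the thresholds $a\equiv0$, $b(s)=0$, and $b(v)=B$ for $v\ne s$. One table then takes $O(Dq^2\log M)$ time. Only $s$ has finished states, so Lemma 5 returns an $s$–$t$ walk. We first delete all edges of cost greater than $C$. Unless stated otherwise, $q=\lceil16/\varepsilon\rceil$.

### Part (a)

Take $w_e=2n\ell_e$, $M=2n^2U$, and the loads (5). Return $\lambda(t)=\lfloor f(t,J)/(2n)\rfloor$ if $f(t,J)<M$, and $\infty$ otherwise.

If $\mathrm{OPT}(t)<\infty$, then $\mathrm{OPT}(t)\le(n-1)U$. Lemma 4 gives $f(t,J)\le2n\,\mathrm{OPT}(t)+n<M$. Hence $\lambda(t)\le\mathrm{OPT}(t)$.

If $\lambda(t)<\infty$, Lemma 5 gives a walk $Q$ with $2n\,\ell(Q)\le f(t,J)$ and load at most $(1+8\theta)K$. By integrality, $\ell(Q)\le\lambda(t)$. Its cost is at most $(1+\varepsilon)C$. ∎

### Part (b)

We exchange the roles of length and cost. Targets with $\mathrm{OPT}(t)=0$ are handled as in Section 4.

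**One scale.** Given $\Lambda>0$, ignore the edges longer than $\Lambda$ and build the table with
$$w_e=2nc_e,\qquad M=2n(C+1),\qquad\kappa_e=\lceil nK\ell_e/\Lambda\rceil/n.$$
Let $j(t)$ be the least $j\in[0,J]$ with $f(t,j)<M$. Set
$$\lambda_\Lambda(t)=(j(t)+4\theta K)\,\Lambda/K,$$
or $\lambda_\Lambda(t)=\infty$ if there is no such $j$.

If $\lambda_\Lambda(t)$ is finite, Lemma 5 gives a walk $Q$ with $\ell(Q)\le\lambda_\Lambda(t)$ and $2n\,c(Q)<2n(C+1)$. By integrality, $c(Q)\le C$. So the budget is respected, and $\lambda_\Lambda(t)\ge\mathrm{OPT}(t)$ at every scale.

Now suppose $\mathrm{OPT}(t)\le\Lambda\le2\,\mathrm{OPT}(t)$. Apply Lemma 4 to a simple optimal path, with $y=K\,\mathrm{OPT}(t)/\Lambda$ and $j=\lfloor y+4\theta K\rfloor\le J$. It gives $f(t,j)\le2nC+n<M$. Hence
$$\lambda_\Lambda(t)\le\mathrm{OPT}(t)+8\theta\Lambda\le(1+16/q)\,\mathrm{OPT}(t). \tag{7}$$

**All targets.** Let $\ell_{\min}$ be the smallest positive length. Run the scales $\Lambda=2^i\ell_{\min}$ for $0\le i\le\lceil\log_2(nW)\rceil$, and return the smallest estimate for each target. Every positive finite optimum has a scale at which (7) applies. The total time is $O(D\varepsilon^{-2}\log(nC)\log(nW))$.

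**One target.** As in [LR01], find the least edge length $\beta$ such that the edges of length at most $\beta$ contain an $s$–$t$ path of cost at most $C$. Binary search does this with $O(\log n)$ Dijkstra computations. If there is no such $\beta$, return $\infty$. Otherwise $0<\beta\le\mathrm{OPT}(t)\le n\beta$.

Run the scales $\Lambda=2^i\beta$ for $0\le i\le\lceil\log_2n\rceil$, with $q=16$. By (7), the smallest estimate $\Lambda^*$ lies in $[\mathrm{OPT}(t),2\,\mathrm{OPT}(t)]$. One more run at scale $\Lambda^*$, with $q=\lceil16/\varepsilon\rceil$, gives a walk of cost at most $C$ and length at most $(1+\varepsilon)\mathrm{OPT}(t)$.

The total time, including extraction and deletion of cycles, is $O(D(\log n+\varepsilon^{-2})\log(nC))$. ∎

## 6. Limits

Theorem 1 handles all targets with no dependence on $W$, but relaxes the budget. Theorem 2(b) keeps the budget, but pays a factor $\log(nW)$ for all targets. A reduction in the style of Roditty and Zwick [RZ11] shows that one of these concessions is conditionally necessary.

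**Proposition 7.** Consider instances with integer costs, whose lengths are zero or powers of two given by their exponents. Suppose that for some $\delta>0$, a word-RAM algorithm computes single-source $(2,1)$-approximate estimates on these instances in time $O(mn^{1-\delta}\operatorname{polylog}C)$. Then APSP with polynomially bounded integer weights has a truly subcubic algorithm.

*Proof.* By [VW18], it suffices to detect a negative triangle in truly subcubic time. We may assume the input is a complete tripartite graph with parts $\{u_i\},\{v_j\},\{z_k\}$, each indexed by $1,\dots,N$, and integer weights $\omega\in[-U,U]$, where $1\le U\le N^{O(1)}$.

Add vertices $s,t_1,\dots,t_N$ and use the following edges.

| Edge | Length | Cost |
|---|---|---|
| $s\to u_i$ | $4^i$ | $3U(N-i)$ |
| $u_i\to v_j$ | $0$ | $U+\omega(u_i,v_j)$ |
| $v_j\to z_k$ | $0$ | $U+\omega(v_j,z_k)$ |
| $z_k\to t_i$ | $0$ | $U+\omega(z_k,u_i)+3Ui$ |

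Set $C=3U(N+1)-1$. A path through $u_h$ to $t_i$ has length $4^h$. Its cost is $3U(N+1+i-h)$ plus a sum of three $\omega$-values.

If $h<i$, the path exceeds the budget. If $h=i$, it is within the budget exactly when it corresponds to a negative triangle. If $h>i$, its length is at least $4^{i+1}$.

Thus $\lambda(t_i)\le2\cdot4^i$ if and only if $u_i$ lies on a negative triangle. The instance has $O(N)$ vertices and $O(N^2)$ edges, which proves the claim. ∎

Two questions remain open. First, the classical $\tilde O(mn/\varepsilon)$ algorithms allow the exactly treated weight to be an arbitrary real, whereas Theorem 2 requires integers and pays for their bit length. We do not know whether $\eta=0$ is attainable in strongly polynomial near-linear time. Second, we do not know whether $\varepsilon^{-2}$ can be reduced to $\varepsilon^{-1}$. The classical bounds remain better when $\varepsilon$ is below roughly $1/n$.
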